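# The Complexity of the Algebraic Closure of Matrix Sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Zariski closure of a finitely generated monoid of rational matrices is computable, and hence so are the polynomial invariants of an affine program. The algorithm that establishes this comes with no complexity bound. We determine the complexity of the problem. Deciding whether the closure has at least a given dimension is PSPACE-complete. Deciding whether it contains a given matrix is NEXPTIME-complete. Equations for the closure can be computed in doubly exponential time, and this is optimal. The same three bounds hold for sets of matrices given by regular languages and by 1-VASS. For monoids of matrices of any fixed size, the closure is computable in polynomial time. The main technical tool is a structure theorem: each irreducible component of the closure is the closure of the image of a single expression $x_0u_1^+x_1\cdots u_k^+x_k$ whose length is singly exponential and independent of the matrix entries.

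## 1 Introduction

### 1.1 Context

Membership in a finitely generated matrix monoid is undecidable, but the Zariski closure of such a monoid can be computed. Derksen, Jeandel and Koiran [9] proved this for groups, and Hrushovski, Ouaknine, Pouly and Worrell [13] for monoids. The latter result yields all polynomial invariants of an *affine program*, that is, a control-flow graph with nondeterministic branching and affine assignments. Ait El Manssour, Naraghi, Shirmohammadi and Worrell [1] extended it to matrix sets given by one-dimensional vector addition systems with states (1-VASS).

Much less is known about the cost of these computations. Invariants up to a prescribed degree can be found by linear algebra [17], but [1, 9, 13] do not bound the degree that is needed. For groups, Nosan et al. [19] give an elementary bound, which is a tall tower of exponentials. Sharper results concern special cases. The case of one generator is analysed in [3]. The linear hull of Bell and Smertnig [4], a coarser closure, is computable in doubly exponential time [5]. Finite monoids have exponential diameter [7], and finiteness was recently placed in PSPACE by Ait El Manssour, Guttenberg, Lhote, Shirmohammadi and Worrell [2]. These authors ask for the complexity of computing the Zariski closure of a general monoid [2, Section 8].

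### 1.2 Main Results

We answer this question with matching upper and lower bounds. In the language of program analysis they say the following.

- Whether an affine program has any nonzero polynomial invariant at a given location is PSPACE-complete.
- Whether some polynomial invariant proves a given configuration unreachable is coNEXPTIME-complete.
- The strongest polynomial invariant is computable in doubly exponential time, and it can require polynomials of doubly exponential degree and length.

The upper bounds extend to the 1-VASS coverability and reachability languages of [1], so the counter does not raise the complexity. The lower bounds rise by one exponential for context-free languages, which model recursive programs.

### 1.3 Examples

Our algorithms describe each component of the closure by a family of words that is dense in it.

**Example 1.** Let
$$a=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad b=\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad c=\begin{pmatrix}1&0\\0&0\end{pmatrix}.$$
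Three entries of $a^ib^ja^k$ are $1+ij$, $j$ and $1+jk$, so the matrices in $a^+b^+a^+$ are dense in $\{\det=1\}$. Also $a^ib^jca^k=(1+ij,\ j)^\top(1,\ k)$, so those in $a^+b^+ca^+$ are dense in $\{\det=0\}$. These two hypersurfaces are the components of the closure of the monoid. ◀

**Example 2.** The positive powers of $a=\operatorname{diag}(2,2^k)$ are dense in the curve $y=x^k$. As noted in [19], the degree of a closure must therefore depend on the entries of the generators. The expression $a^+$ does not. ◀

### 1.4 Discussion

Several ingredients come from earlier work. Induction on rank and the use of exterior powers to shorten paths are from [13]. Rewriting a product of constant rank inside a group appears in [7, 13], and is developed further in [2, 10]. Multiplying irreducible sets until the dimension stops growing is from [9], and Masser's bound is applied to closures in [19]. The interleaving construction of Section 7 adapts [1, Section 6]. What is new is the exponential bound on the description of every component, the algorithms that exploit it, and the lower bounds.

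Our PSPACE-hardness proof needs a dimension threshold that grows with the input. It does not settle whether finiteness, the case of dimension zero, is PSPACE-hard. For context-free languages we prove only lower bounds. Our 1-VASS have weights in $\{-1,0,1\}$ and no zero tests.

## 2 Summary and Overview

### 2.1 The Closure Problems

Closures are taken over $K=\overline{\mathbb Q}$. A *system* is a finite directed multigraph with $q$ vertices and edge set $\Sigma$, together with a labelling $\varphi:\Sigma\to M_d(\mathbb Q)$. We extend $\varphi$ multiplicatively to paths and write
$$Z_{s,t}=\overline{\{\varphi(w): w\text{ is a path from }s\text{ to }t\}}.$$

An *instance* consists of a system, vertices $s,t$, and a polynomial map $\pi:M_d(K)\to K^n$ with rational coefficients, degree at most $3$, and $n\le d^2$. Its *closure* is $Z=\overline{\pi(Z_{s,t})}$. Taking $\pi$ to be the identity gives matrix sets defined by finite automata, and the case $q=1$ gives monoids. An affine program with a given initial valuation is an instance in which $\pi$ is linear.

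We study three problems.

- **Dimension:** given $m$, is $\dim Z\ge m$?
- **Membership:** does a given rational point lie in $Z$?
- **Equations:** compute rational polynomials whose common zero set is $Z$.

**Theorem 1.** *The following hold for finitely generated monoids, regular languages, affine programs, and 1-VASS coverability and reachability languages.*

1. *Dimension is PSPACE-complete.*
2. *Membership is NEXPTIME-complete.*
3. *Equations is solvable in doubly exponential time, and may require output of doubly exponential length.*

*For monoids with $d$ fixed, Equations is solvable in polynomial time.*

### 2.2 Short Patterns

A *pattern* from $s$ to $t$ is an expression
$$P=x_0u_1^+x_1\cdots u_k^+x_k,$$
where $x_0u_1x_1\cdots u_kx_k$ is a path from $s$ to $t$ and each $u_i$ is a nonempty closed path, called a *cycle* of $P$. The length of this path is the *size* of $P$. An *unfolding* of $P$ is a path $x_0u_1^{n_1}\cdots u_k^{n_k}x_k$ with all $n_i\ge1$. We write $[P]\subseteq Z_{s,t}$ for the closure of the set of values of the unfoldings.

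**Theorem 2.** *Every irreducible component of $Z_{s,t}$ equals $[P]$ for a pattern $P$ with at most $d^2$ cycles and size at most*
$$N=q^{3d+3}\,2^{O(d^4)}.$$

We prove a version for groups in Section 4, and then descend through the ranks in Section 5. One difficulty is that replacing a matrix by a component that contains it can raise the rank of a product. We handle this by factoring a path into as few pieces as possible, each being an edge or having its value in a component of higher rank.

### 2.3 Algorithms

Since $N$ depends on $q$ only through $q^{O(d)}$, we can allow exponentially large graphs. An instance is *succinct* if its vertices and edges are strings of length polynomial in the input size, and edges can be recognized, and their endpoints and labels computed, in polynomial time. The map $\pi$ is given explicitly.

**Theorem 3.** *For succinct instances, Dimension is in PSPACE, Membership is in NEXPTIME, and Equations is solvable in doubly exponential time. For explicit instances with $d$ and $q$ fixed, Equations is solvable in polynomial time.*

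The matrices of a pattern can have exponentially many bits, so they cannot be stored in polynomial space. We express the dimension through the rank of an exponentially large matrix and compute that rank modulo a small prime.

**Proposition 4.** *The closure of the image of a 1-VASS coverability or reachability language is the closure of a succinct instance that can be constructed in polynomial time.*

### 2.4 Lower Bounds

**Theorem 5.** *For monoids of integer matrices, Dimension is PSPACE-hard and Membership is NEXPTIME-hard. Moreover, for each $m\geq1$ there are $2m+2$ matrices of size $4m+8$, with entries in $\{0,1,2,3\}$, such that any rational equations for the closure of the monoid they generate include one whose degree and number of monomials are both at least $2^{2^m-1}$.*

The last two assertions use a binary counter to isolate a very large finite set of products from the rest of the closure.

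A monoid is a special case of each of the other models. For programs, take the matrix entries as variables. Thus Theorem 1 follows from Theorem 3, Proposition 4 and Theorem 5.

## 3 Algebraic Geometry Background

We refer to [14] for algebraic groups. Products of irreducible sets are irreducible, as are closures of their images under polynomial maps. Finitely many nonempty open subsets of an irreducible set have a dense intersection. By continuity of multiplication, $[PP']=\overline{[P][P']}$.

**Fact 6.**

1. A nonempty closed subsemigroup of $\mathrm{GL}_r(K)$ is a group [1, Fact 9]. In particular, $\{g^n:n\ge n_0\}$ is dense in $\overline{\langle g\rangle}$ for every $n_0$.
2. A subgroup generated by irreducible closed sets containing $1$ is closed and connected [14, §7.5].
3. If $g=g_sg_u$ is the Jordan decomposition, then $\overline{\langle g\rangle}\cong\overline{\langle g_s\rangle}\times\overline{\langle g_u\rangle}$. The second factor is trivial or isomorphic to $(K,+)$. The first is conjugate to the group of diagonal matrices that satisfy all multiplicative relations among the eigenvalues of $g$. It is connected if and only if those eigenvalues generate a torsion-free group [14, §§15–16].

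As in [1], a matrix $E$ is *stable* if $\operatorname{rk}E=\operatorname{rk}E^2$. Suppose that $E$ is rational and stable, of rank $r$. The matrices with the same image and kernel as $E$ form a group $\mathbb G(E)$, which consists of the matrices of rank $r$ in $E\,M_d(K)\,E$. Restriction to the image identifies $\mathbb G(E)$ with $\mathrm{GL}_r(K)$, and this identification preserves rational points.

The next lemma is the stabilization argument that underlies [17]. Put $R(\delta)=\binom{d^2+\delta}{\delta}$.

**Lemma 7.**

1. *Let $F\subseteq M_d(K)$. If a polynomial of degree at most $\delta$ vanishes on all nonempty products of at most $R(\delta)$ elements of $F$, then it vanishes on all nonempty products.*
2. *Let $f(X_1,\ldots,X_k)$ have degree at most $\delta$ in the entries of each $X_i$. If $f(M_1^{n_1},\ldots,M_k^{n_k})\neq0$ for some positive exponents, then this holds for some exponents in $\{1,\ldots,R(\delta)\}$.*

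*Proof.* Let $U_j$ be the space of polynomials of degree at most $\delta$ that vanish on the nonempty products of length at most $j$. Then
$$U_{j+1}=\{f\in U_1: (X\mapsto f(XM))\in U_j\text{ for all }M\in F\}.$$
The decreasing chain $(U_j)$ is therefore constant after its first repetition. Since $\dim U_0=R(\delta)$, Item 1 follows. For Item 2, apply Item 1 to one exponent at a time. □

The *degree* of a closed set is the sum of the degrees of its irreducible components.

**Fact 8** (Heintz [11]). The degrees of $X\cap Y$ and $X\times Y$ are at most $\deg X\cdot\deg Y$. The closure of a linear image of $X$ has degree at most $\deg X$. The set $X$ is the common zero set of polynomials of degree at most $\deg X$.

By passing to the graph, it follows that $\deg\overline{f(X)}\le\delta^n\deg X$ for a polynomial map $f$ into $K^n$ of degree at most $\delta$, where $\delta\geq1$.

**Fact 9** (Masser [16]). Let $\lambda_1,\ldots,\lambda_m$ be nonzero elements of a number field of degree $D$, with logarithmic height at most $h$, where $h\ge1$. The lattice $\{v\in\mathbb Z^m:\prod_i\lambda_i^{v_i}=1\}$ has a basis whose entries have absolute value at most $(2mDh)^{O(m)}$.

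## 4 Short Products in Matrix Groups

In this section closures are taken in $\mathrm{GL}_r(K)$, and $G^\circ$ denotes the identity component of $G$.

**Lemma 10.**

1. *For each $g\in\mathrm{GL}_r(\mathbb Q)$ there is a positive integer $e\le2(r!)^2$ such that $\overline{\langle g^e\rangle}$ is connected.*
2. *If the rational points of a closed group $G\le\mathrm{GL}_r(K)$ are dense, then $[G:G^\circ]\le2^{O(r^3)}$.*

*Proof.* The eigenvalues of $g$ generate a subgroup $\Lambda$ of the multiplicative group of a field of degree at most $r!$. Its torsion subgroup is cyclic, of some order $e$. Euler's totient of $e$ is at most $r!$ and at least $\sqrt{e/2}$, so $e\le2(r!)^2$. The eigenvalues of $g^e$ generate the torsion-free group $\Lambda^e$. Item 1 now follows from Fact 6.

For Item 2, there is a finite subgroup $\Phi\le G$ with $\Phi G^\circ=G$ [6, Lemme 5.11]. By the Jordan–Schur theorem [8, §36], $\Phi$ has an abelian subgroup $A$ of index at most $(\sqrt{8r}+1)^{2r^2}$. Being finite and diagonalizable, $A$ is generated by $r$ elements. Each coset of $G^\circ$ contains a rational point, so by Item 1 each element of $G/G^\circ$ has order at most $2(r!)^2$. Hence the image of $A$ in $G/G^\circ$ has at most $(2(r!)^2)^r$ elements. □

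**Proposition 11.** *There is $\kappa=2^{O(r^3)}$ with the following property. Let $\mathcal T$ be a nonempty finite family of irreducible closed subsets of $\mathrm{GL}_r(K)$, each with dense rational points. Choose a rational point $f_T$ in each $T\in\mathcal T$, and let $F$ be the set of chosen points. Let $G$ be the smallest closed group containing every $T$.*

*Then each component of $G$ is the closure of a product of at most $\kappa$ sets, each of which is*

- *a member of $\mathcal T$, or*
- *a singleton $\{f\}$ with $f\in F$, or*
- *a connected group $\overline{\langle u\rangle}$, where $u$ is a nonempty product of at most $\kappa$ elements of $F$.*

*Proof.* Write $F^{\le j}$ for the set of products of at most $j$ elements of $F$. The rational points of $G$ are dense, so $m=[G:G^\circ]$ is bounded by Lemma 10. Since $T\subseteq f_TG^\circ$, the set $F$ generates $G/G^\circ$. Thus every coset of $G^\circ$ meets $F^{\le m-1}$. Put
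$$\delta=r(2r^2+1),\qquad b=\max\Big\{2m,\binom{r^2+\delta}{\delta}\Big\}.$$

For each nonempty product $u$ of length at most $b$, use Lemma 10 to choose a connected group $\overline{\langle u^e\rangle}$. Let $\mathcal A$ consist of these groups and the members of $\mathcal T$. Give each $A\in\mathcal A$ a base point $a_A$, namely $1$ for the groups and $f_T$ for $T$.

Let $H_j$ be the group generated by the sets $wAa_A^{-1}w^{-1}$ with $A\in\mathcal A$ and $w\in F^{\le j}$. These groups are closed and connected, so $H_j=H_{j+1}$ for some $j\le r^2$. Call this group $H$. It is normalized by $F$, and $T\subseteq Hf_T$ for all $T$. Hence $H$ is normal in $G$, and by Fact 6 the nonempty products of elements of $F$ have dense image in $G/H$. The rational points of $H$ are dense. By construction, each element of $F^{\le b}$ has finite order modulo $H$.

**Claim 11.1.** *$H=G^\circ$.*

*Proof of Claim.* Let $\tau(g)$ be the trace of the adjoint action of $g\in G$ on $\mathfrak g/\mathfrak h$, the Lie algebra of $G/H$. It is a linear function of the conjugation map $X\mapsto gXg^{-1}$. Hence $\det(g)\tau(g)$ agrees on $G$ with a polynomial of degree at most $r$.

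Both $\mathfrak g$ and $\mathfrak h$ are defined over $\mathbb Q$. For $g\in F^{\le b}$, the number $\tau(g)$ is therefore rational and a sum of at most $r^2$ roots of unity. So it is an integer in $[-r^2,r^2]$, and the polynomial
$$\prod_{i=-r^2}^{r^2}\big(\det(g)\tau(g)-i\det(g)\big)$$
vanishes on $F^{\le b}$. Its degree is at most $\delta$, so by Lemma 7 it vanishes on all products of elements of $F$. As $\tau$ is a regular function on $G/H$, it takes only finitely many values. Thus $\tau=\dim(\mathfrak g/\mathfrak h)$ on $G^\circ$.

Let $F_0=F^{\le2m}\cap G^\circ$. For each $c\in G/G^\circ$ choose $x_c,y_c\in F^{\le m-1}$ representing $c$ and $c^{-1}$, with $x_1=y_1=1$. By Schreier's lemma, $\langle F\rangle\cap G^\circ$ is generated by the elements
$$x_cfx_{cf}^{-1}=(x_cfy_{cf})(x_{cf}y_{cf})^{-1}\qquad(f\in F).$$
Hence $F_0$ generates a dense subgroup of $G^\circ/H$.

Each element of $F_0$ acts on $\mathfrak g/\mathfrak h$ with finite order and with trace equal to the dimension, so it acts trivially. The connected group $G^\circ/H$ thus has trivial adjoint representation, and in characteristic zero this makes it commutative. It has a dense subgroup generated by finitely many torsion elements. It is therefore finite, and so trivial. ♣

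Start with $Y=\{1\}$. While there are $w\in F^{\le r^2}$ and $A\in\mathcal A$ with $\dim\overline{YwA}>\dim Y$, replace $Y$ by $\overline{YwA}$. The set $Y$ stays irreducible, and the process stops after at most $r^2$ steps.

At the end, $Ywa=\overline{YwA}=Ywa_A$ for all such $w,A$ and all $a\in A$. So right multiplication by each generator of $H$ preserves $Y$. By the claim, $Y$ is a coset of $G^\circ$. The other components are the sets $Yw$ with $w\in F^{\le m-1}$. We have used at most $r^2(r^2+1)+m$ factors, and each cyclic factor has a generator of length at most $2(r!)^2b$. □

## 5 Short Patterns in Matrix Monoids

Call a pattern *connected* if, for each of its cycles $u$, the matrix $\varphi(u)$ is stable and generates a connected closed subgroup of $\mathbb G(\varphi(u))$. In that case $[P]$ is irreducible. The *rank* of a set of matrices is the largest rank of a member, and the rank of $P$ is that of $[P]$.

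For connected patterns $B,B'$ of rank $r$, write $B\to B'$ if $B$ ends where $B'$ starts and $BB'$ has rank $r$.

Suppose that matrices $M_1,\ldots,M_n$ and all products $M_iM_{i+1}$ have rank $r$. Then $M_i$ maps $\operatorname{im}M_{i+1}$ onto $\operatorname{im}M_i$, so $M_1\cdots M_n$ has rank $r$. Along a walk $B_1\to\cdots\to B_n$, each condition $\operatorname{rk}M_iM_{i+1}=r$ defines a nonempty open subset of the irreducible set $\prod_i[B_i]$. These conditions can be met together, and therefore

$$B_1\to\cdots\to B_n\quad\text{implies that }B_1\cdots B_n\text{ has rank }r.\tag{1}$$

**Lemma 12.** *Let $D=q2^d$, and consider the graph defined by $\to$ on any set of connected patterns of rank $r$.*

1. *If there is a nonempty walk from $B$ to $B'$, then there is one with at most $D$ arrows.*
2. *A walk has at most $2D$ arrows that join different strongly connected components.*

*Proof.* Suppose that $B_i\to B'_i$ for $1\le i\le k$, while $B_i\not\to B'_j$ whenever $i<j$. We show that $k\le D$.

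Choose $M_i\in[B_i]$ and $M_i'\in[B_i']$ with $\operatorname{rk}M_iM_i'=r$. The exterior powers $\Lambda^rM_i$ and $\Lambda^rM'_i$ have rank one. Let $\rho_i$ be a nonzero row of the former and $\gamma_i$ a nonzero column of the latter. Then $\rho_i\gamma_j\ne0$ if and only if $\operatorname{rk}M_iM'_j=r$. Tensor $\rho_i$ with the unit vector of the last vertex of $B_i$, and $\gamma_j$ with that of the first vertex of $B'_j$. The resulting vectors have at most $D$ coordinates, and their pairings form a triangular matrix with nonzero diagonal. Hence $k\le D$.

For Item 1, apply this to the arrows of a shortest nonempty walk. For Item 2, apply it to the first, third, fifth, etc. of the arrows that change component, listed in reverse order. □

**Proposition 13.** *Let $0\le r\le d$ and $\ell\ge1$. Suppose that, for all $s,t$, each component of $Z_{s,t}$ of rank greater than $r$ is $[P]$ for a connected pattern of size at most $\ell$. Then each component of rank $r$ is $[P]$ for a connected pattern of size at most $\ell'=q^3\,2^{O(d^3)}\ell$.*

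*Proof.* We show that for every path $w$ with $\operatorname{rk}\varphi(w)=r$ there is a connected pattern $P$ of size at most $\ell'$, with the same endpoints, such that $\varphi(w)\in[P]$. This suffices. A component $C$ of rank $r$ has a dense set of such values, and there are finitely many patterns of bounded size. So $C\subseteq[P]\subseteq Z_{s,t}$ for one of them, and $C=[P]$ because $[P]$ is irreducible.

Call a nonempty path a *piece* if it is a single edge, or if its value lies in a component of rank greater than $r$ of the set $Z_{s',t'}$ given by its endpoints. Write $w=w_1\cdots w_m$ with as few pieces as possible. For each $i$ there is a connected pattern $P_i$ of size at most $\ell$, with the endpoints of $w_i$, such that $\varphi(w_i)\in[P_i]$. We may assume that $m\ge2$.

Each $P_iP_{i+1}$ has rank at most $r$. Otherwise the irreducible set $[P_iP_{i+1}]$ would lie in a component of rank greater than $r$, and $w_iw_{i+1}$ would be a piece.

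Call a connected pattern a *block* if it has rank $r$ and size between $1$ and $3\ell$. Group the $P_i$ in consecutive pairs, with one triple if $m$ is odd, and discard any group of size zero. Since $\varphi(w)$ has rank $r$, the groups are blocks and form a walk. By Lemma 12, this walk splits into at most $2D+1$ segments, each inside one strongly connected component of the graph of blocks. It remains to prove the following claim and concatenate the resulting patterns.

**Claim 13.1.** *Let $B_1\to\cdots\to B_n$ be such a segment. Then $[B_1\cdots B_n]$ is covered by sets $[P]$, where $P$ ranges over connected patterns of size at most $D^2\,2^{O(d^3)}\ell$ with the same endpoints.*

*Proof of Claim.* We may assume that $n\ge2$. We first choose a group in which to work. By Lemma 12 there is a closed walk $W_1\to\cdots\to W_k\to W_1$ through $B_1$ with $2\le k\le2D$; if necessary, traverse a loop twice. The open conditions used for (1) can be met for all cyclically consecutive pairs at once. Hence $W_1\cdots W_k$ has an unfolding $z$ with $\operatorname{rk}\varphi(z)^2=r$. By Lemma 7, applied to a minor of this square, we can take all exponents to be at most $R(2d)$. Put $\mathbb G=\mathbb G(\varphi(z))$.

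Regard $z$ as a pattern without cycles. Then $W_k\to z\to W_1$, so adding $z$ to the graph of blocks places it in the same strongly connected component as the $B_i$. By Lemma 12 there are walks
$$\underbrace{z\to\cdots}_{\alpha_i}\to B_i\to\underbrace{\cdots\to z}_{\beta_i},$$
where each of the concatenations $\alpha_i,\beta_i$ consists of at most $D$ patterns.

Consider the patterns $\alpha_iB_i\beta_i$ and $\alpha_iB_iB_{i+1}\beta_{i+1}$. They have size $D^22^{O(d^2)}\ell$, they begin and end with $z$, and by (1) they have rank $r$. For each such pattern $P$, the set $T=[P]\cap\mathbb G$ is irreducible, closed in $\mathbb G$, dense in $[P]$, and has dense rational points. By Lemma 7 it contains the value $f_T$ of an unfolding with exponents at most $R(d)$.

Apply Proposition 11 to these sets and points, and let $G\le\mathbb G$ be the resulting group. Each of the three kinds of factor in that proposition is dense in the closure of a connected pattern. Thus each component $Y$ of $G$ is dense in $[P_Y]$ for a connected pattern $P_Y$ of size $D^22^{O(d^3)}\ell$ that starts and ends at the endpoint of $z$.

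Now choose $A_i\in[\alpha_i]$, $M_i\in[B_i]$ and $C_i\in[\beta_i]$. For a dense open set of choices, all the matrices
$$g_i=A_iM_iC_i,\qquad h_i=A_iM_iM_{i+1}C_{i+1}$$
have rank $r$, and hence lie in $G$. For such a choice, with inverses taken in $\mathbb G$,
$$M_i=M_iC_i\,g_i^{-1}A_iM_i.\tag{2}$$
To see this, let $X$ be the difference of the two sides. Then $A_iXC_i=0$. Since $\operatorname{im}X\subseteq\operatorname{im}M_i$ and $A_i$ is injective on $\operatorname{im}M_i$, we get $XC_i=0$. So $X$ vanishes on $\operatorname{im}C_i+\ker M_i$, which is the whole space because $\operatorname{rk}M_iC_i=\operatorname{rk}M_i$.

Multiplying the identities (2) gives
$$M_1\cdots M_n=M_1C_1\,\big(g_1^{-1}h_1g_2^{-1}\cdots h_{n-1}g_n^{-1}\big)\,A_nM_n.$$
The bracketed factor lies in $G$. Taking closures, we obtain
$$[B_1\cdots B_n]\subseteq\bigcup_Y\,[B_1\beta_1\,P_Y\,\alpha_nB_n],$$
where $Y$ ranges over the components of $G$. ♣

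The claim gives $\ell'=(2D+1)D^22^{O(d^3)}\ell$, as required. □

**Lemma 14.** *For each connected pattern $P$ there is a pattern $P'$ with $[P']=[P]$ that has at most $d^2$ cycles and is at most $4^{d^2}$ times as large.*

*Proof.* Let $H_i$ be the connected group generated by the $i$-th cycle, and put $X_i=\varphi(x_i)$. The map
$$\mu(h_1,\ldots,h_k)=X_0h_1X_1\cdots h_kX_k$$
from $\prod_iH_i$ to $[P]$ has dense image. In characteristic zero its differential has rank $m=\dim[P]\le d^2$ at some point. The image of the differential at $h$ is spanned by the matrices
$$\mu(h_1,\ldots,Ah_i,\ldots,h_k),\qquad A\in\operatorname{Lie}H_i,\quad 1\le i\le k.$$
Choose $m$ pairs $(i,A)$, and $m$ coordinates, for which the corresponding minor is not identically zero.

This minor has degree at most $m$ in each $h_i$. By density and Lemma 7, it is nonzero at a point $h_i=\varphi(u_i)^{n_i}$ with all $n_i\le R(d^2)\le4^{d^2}$. Replace $u_i^+$ by $u_i^{n_i}$ for each index $i$ that occurs in none of the chosen pairs. The resulting pattern $P'$ has at most $m$ cycles, and the same minor shows that $\dim[P']\ge m$. Since $[P']\subseteq[P]$ and $[P]$ is irreducible, the two are equal. □

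*Proof of Theorem 2.* The hypothesis of Proposition 13 is vacuous for $r=d$ and $\ell=1$. Apply the proposition for $r=d,d-1,\ldots,0$, and then apply Lemma 14. □

## 6 Algorithms for the Closure Problems

Fix an instance whose labels and map $\pi$ each have bit-size at most $h$. Call a pattern from $s$ to $t$ *short* if it has size at most $N$ and at most $d^2$ cycles. Writing $V_P=\overline{\pi([P])}$, Theorem 2 gives
$$Z=\bigcup_{P\text{ short}}V_P.\tag{3}$$
The next bound holds for all short patterns, so the algorithms never have to test connectedness.

**Lemma 15.** *There is a bound $\Delta=(2Nh)^{\operatorname{poly}(d)}$ such that $\deg V_P\le\Delta$ for every short pattern $P$.*

*Proof.* Let $M$ be the value of a cycle of $P$, with distinct nonzero eigenvalues $\lambda_1,\ldots,\lambda_m$. They have logarithmic height at most $Nh\operatorname{poly}(d)$ and lie in a field of degree at most $d!$. By the Jordan normal form there is a polynomial map $f$ of degree at most $d$ with
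$$M^j=f(j,\lambda_1^j,\ldots,\lambda_m^j)\qquad(j\ge d).$$
By Fact 6, these arguments are dense in $K\times T$, where $T\subseteq(K^\times)^m$ is defined by the multiplicative relations among the $\lambda_i$.

By Fact 9, $T$ is a projection of the set defined by $y_0y_1\cdots y_m=1$ and at most $m$ binomials of degree $(2Nh)^{\operatorname{poly}(d)}$. Fact 8 now bounds the degree of $\overline{\{M^j:j\ge1\}}$ by $(2Nh)^{\operatorname{poly}(d)}$, since the powers below $d$ add fewer than $d$ points. Finally, $V_P$ is the closure of the image of a product of at most $d^2$ such sets under a map of degree at most $3d^2$. Apply Fact 8 again. □

For $\delta\geq1$, define the *test matrix* $\mathcal M(P,\delta)$. Its rows are indexed by the unfoldings $w$ of $P$ with exponents at most $R(3\delta)$. Its columns are indexed by the monomials of degree at most $\delta$ in $n$ variables. Each entry is the value of the monomial at $\pi(\varphi(w))$.

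By Lemma 7, the kernel of $\mathcal M(P,\delta)$ is the space of polynomials of degree at most $\delta$ that vanish on $V_P$. The matrix is rational, and both it and a basis of its kernel can be computed in time $(2Nh\delta)^{\operatorname{poly}(d)}$.

*Proof of Theorem 3.* For a succinct instance, $N$, $\Delta$ and the bit-size of $\mathcal M(P,\Delta)$ are at most exponential in the input size.

*Membership.* Guess a short pattern $P$ and compute the kernel of $\mathcal M(P,\Delta)$. By Fact 8 and Lemma 15, its zero set is $V_P$. Accept if the given point lies in this set. Correctness follows from (3).

*Equations.* There are at most $\nu=(|\Sigma|+3)^{N+2d^2}$ short patterns, so $\deg Z\le\nu\Delta$. By Fact 8, the common kernel of the matrices $\mathcal M(P,\nu\Delta)$ defines $Z$. It can be computed in time $(2\nu Nh)^{\operatorname{poly}(d)}$. This is doubly exponential in general. For explicit instances with $d$ and $q$ fixed, $N$ is constant and the time is polynomial.

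*Dimension.* A closed set has dimension at least $m$ if and only if its projection onto some set $J$ of $m$ coordinates is dense. If this projection of $V_P$ is not dense, then by Fact 8 it satisfies a nonzero equation of degree at most $\Delta$. Let $\mathcal M_J(P)$ consist of the columns of $\mathcal M(P,\Delta)$ whose monomials involve only coordinates in $J$. By (3),
$$\dim Z\ge m\iff\mathcal M_J(P)\text{ has full column rank for some short }P\text{ and some }J\text{ with }|J|=m.$$

Call a prime $p$ *admissible* for $P$ if it divides no denominator in $\pi$ or in the labels used by $P$. Full column rank modulo an admissible prime implies full column rank over $\mathbb Q$. Conversely, suppose that a maximal minor is nonzero. The product of its numerator and those denominators has exponentially many bits. Some prime with polynomially many bits does not divide it, and that prime is admissible and preserves the rank.

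The algorithm guesses $J$ and such a prime $p$. It then guesses $P$ one edge at a time, checking endpoints and admissibility as it goes. It stores a length counter, the current vertex, the first vertex of the current cycle, and the at most $2d^2+1$ matrices $\varphi(x_i),\varphi(u_i)$ modulo $p$. From these data, any entry of $\mathcal M_J(P)$ modulo $p$ is computable in polynomial time by repeated squaring.

The rank of a matrix with at most $S$ rows and columns, over any field, is determined by uniform arithmetic circuits of size $S^{O(1)}$ and depth $O(\log^2S)$ [18]. Here $S$ is exponential, so depth-first evaluation over $\mathbb F_p$ takes polynomial space. The whole algorithm runs in nondeterministic polynomial space, and Savitch's theorem completes the proof. □

## 7 Reduction from 1-VASS

A 1-VASS is given by a system with initial vertex $s$, final vertex $t$, and edge weights $\omega(\sigma)\in\{-1,0,1\}$. Its reachability language $L_R$ consists of the paths from $s$ to $t$ of weight zero whose prefixes all have nonnegative weight. Coverability omits the condition on the total weight. It reduces to reachability by adding a new final vertex with a decrementing loop, labelling the new edges by the identity.

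*Proof of Proposition 4.* We use [1, Proposition 4]. For a morphism into $M_e(\mathbb Q)$ and $\eta=2^{e(e+3)}+1$, it states that every word of weight $\eta$ has a factor of positive weight with stable image, and that every word of weight $-\eta$ has such a factor of negative weight.

Apply this with $e=q(d+1)$ to the morphism that sends an edge $\sigma$ from $i$ to $j$ to $E_{ij}\otimes(\varphi(\sigma)\oplus1)$, where $E_{ij}$ is a matrix unit. A nonempty path with stable image under this morphism is closed and has stable image under $\varphi$.

An *ascent* is a path from $s$ of weight $\eta$ whose proper prefixes have weights in $[0,\eta-1]$. A *descent* is a path to $t$ of weight $-\eta$ whose proper suffixes have weights in $[1-\eta,0]$. Define three sets of paths from $s$ to $t$ of weight zero.

- $L_0$ consists of the paths in $L_R$ whose prefixes all have weight below $\eta$.
- $L_1$ consists of the paths $xzy$ in which $x$ is an ascent and $y$ is a descent.
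- $L_2$ consists of the paths $w_1w_2w_3$ in which $w_1$ begins with an ascent, $w_3$ ends with a descent, and some interleaving of $w_1,w_2,w_3$ has all prefix weights in $[-2\eta,2\eta]$.

Then $L_0\subseteq L_R\subseteq L_0\cup L_1$ and $L_2\subseteq L_1$.

**Claim 4.1.** *$\varphi(L_1)\subseteq\overline{\varphi(L_R\cap L_2)}$.*

*Proof of Claim.* Let $w=xzy\in L_1$. Write $x=x_1ux_2$ and $y=y_1vy_2$, where $u,v$ are closed paths with stable values, $a=\omega(u)>0$ and $b=-\omega(v)>0$. Put
$$w(j)=(x_1u^{1+jb}x_2)\;z\;(y_1v^{1+ja}y_2).$$
This path has weight zero. Its first part has nonnegative prefix weights and total weight $\eta+jab$, and its last part has nonpositive suffix weights. Hence $w(j)\in L_R$ for $j\ge|z|$. The first part begins with an ascent and the last ends with a descent.

For $j\ge|z|$, interleave the three parts as follows.

1. Read $x_1$ and then $y_1$.
2. Read $z$ one edge at a time. If the next edge would take the total above $\eta$, first read a copy of $v$. If it would take the total below $-\eta$, first read a copy of $u$.
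3. While copies of both $u$ and $v$ remain, read $u$ if the total is nonpositive and $v$ otherwise. Then read the remaining copies, which move the total monotonically to $-\omega(x_2y_2)\in[-\eta,\eta]$.
4. Read $x_2$ and then $y_2$.

Between these factors the total lies in $[-\eta,\eta]$. Every factor of $x$ or $y$ has weight in $[-\eta,\eta]$, so the total always lies in $[-2\eta,2\eta]$. Thus $w(j)\in L_2$.

The matrix $E=\varphi(u)^b\oplus\varphi(v)^a$ is stable, and $\varphi(w(j))$ is a polynomial function of $E^j$. By Fact 6, the identity of $\mathbb G(E)$ lies in the closure of the large powers of $E$. Substituting it for $E^j$ gives $\varphi(w)$. ♣

It follows that $\overline{\varphi(L_R)}=\overline{\varphi(L_0\cup L_2)}$.

A finite automaton can read the interleavings that define $L_2$. It guesses the two vertices at which the three paths meet. It stores the current vertex of each path, the running total, and two counters bounded by $\eta$ that check the ascent and the descent, guessing where the descent starts. Its states have polynomially many bits.

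Label a step that reads $\sigma$ in the $i$-th path by the matrix with three diagonal blocks, of which the $i$-th is $\varphi(\sigma)$ and the others are identities. A separate branch reads $L_0$ using only the first block. Add a source and a sink, joined to the initial and accepting states by edges labelled with the identity. Let $\pi$ multiply the three diagonal blocks. This is the required succinct instance. □

## 8 Lower Bounds

### 8.1 Dimension

We reduce from the PSPACE-complete problem of deciding whether deterministic automata $\mathcal D_1,\ldots,\mathcal D_m$ accept a common word [15]. Let $A_i(\sigma)$ be the transition matrices of $\mathcal D_i$, let $\alpha_i$ be its initial row vector, and let $\beta_i$ be its accepting column vector. Add letters $\#_1,\ldots,\#_m$ and set
$$\varphi(\sigma)=\bigoplus_iA_i(\sigma),\qquad\varphi(\#_j)=\bigoplus_i2^{\delta_{ij}}\beta_i\alpha_i,$$
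where $\delta_{ij}$ is the Kronecker delta. Each block of a product is a scalar multiple of a $0/1$ matrix.

Suppose that no word is accepted by all the automata. If a product contains at least two new letters, then some automaton rejects the word between two consecutive ones, and the corresponding block is zero. These products lie in finitely many linear spaces of dimension at most $m-1$. The other products form a finite set. So the closure has dimension less than $m$.

If all the automata accept $w$, then each $e_i=\beta_i\alpha_iA_i(w)$ is a nonzero idempotent. The products of the matrices $\varphi(\#_jw)$ include $\bigoplus_i2^{k_i}e_i$ for all positive $k_1,\ldots,k_m$. So the closure has dimension at least $m$. This proves the first assertion of Theorem 5.

For the formulation in Section 1.2, let a program apply these matrices to the row vector $(\alpha_1,\ldots,\alpha_m)$. Add a final location at which every variable, other than the $m$ variables of the initial states, can be incremented at will. By the same argument, the valuations reachable there are dense exactly when there is a common word.

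### 8.2 Membership and Degree

A *linear representation* $(\alpha,A,\beta)$ consists of a row vector, a matrix morphism and a column vector. It computes the function $w\mapsto\alpha A(w)\beta$.

**Lemma 16.** *Given $m$ in unary and an integer linear representation of $f:\Gamma^*\to\mathbb Z$, one can construct in polynomial time integer generators of a monoid $S$, and a line $y\mapsto M(y)$ along which only one matrix entry varies, such that*
$$M(y)\in\overline S\iff y=f(w)\text{ for some }w\text{ with }1\le|w|<2^m.$$

*Proof.* Use the alphabet $\Gamma\times\{1,\ldots,m\}$, and let $f$ ignore the second component. The letter $(\gamma,i)$ stands for an increment of an $m$-bit counter that sets bit $i$ and clears all lower bits. For $1\le j\le m$, define
$$A_j(\gamma,i)=\begin{pmatrix}0&0\\1&0\end{pmatrix}\text{ if }j<i,\qquad\begin{pmatrix}0&1\\0&0\end{pmatrix}\text{ if }j=i,\qquad\begin{pmatrix}1&0\\0&1\end{pmatrix}\text{ if }j>i.$$
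Put $c_j(w)=(1,0)A_j(w)(1,1)^\top\in\{0,1\}$. All the $c_j(w)$ equal $1$ exactly when the second components of $w$ describe successive increments from zero. There is one such sequence of each length below $2^m$, and none of greater length. Let $c_0(w)$ be $1$ for nonempty $w$ and $0$ otherwise. It also has a representation of dimension two.

Add two letters $\triangleright$ and $\triangleleft$. Extend each representation $(\alpha,A,\beta)$ by a first and a last coordinate:
$$\hat A(\sigma)=\begin{pmatrix}0&0&0\\0&A(\sigma)&0\\0&0&0\end{pmatrix},\quad\hat A(\triangleright)=\begin{pmatrix}0&\alpha&0\\0&0&0\\0&0&0\end{pmatrix},\quad\hat A(\triangleleft)=\begin{pmatrix}0&0&0\\0&0&\beta\\0&0&0\end{pmatrix}.$$
The top-right entry of $\hat A(v)$ is zero unless $v=\triangleright w\triangleleft$ for a word $w$ without the new letters. In that case it is $\alpha A(w)\beta$, and all other entries are zero.

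Let $S$ be the image of the direct sum of the extended morphisms for $c_0,\ldots,c_m,f$. Let $M(y)$ have top-right entries $1,\ldots,1,y$ in these blocks and zeros elsewhere. Let $\chi$ be the product of the top-right entries of the first $m+1$ blocks.

The polynomial $\chi$ vanishes on $S$, except at the finitely many points $M(f(w))$ with $1\le|w|<2^m$. Hence these are also the only points of $\overline S$ at which $\chi$ is nonzero. Since $\chi(M(y))=1$, the lemma follows. □

*Proof of Theorem 5, concluded.* For $w\in\{1,2\}^*$, let $\operatorname{val}(w)$ be the number with ternary expansion $w$. This function is injective. It is represented by $\alpha=(1,0)$, $\beta=(0,1)^\top$ and $A(\gamma)=\left(\begin{smallmatrix}1&\gamma\\0&3\end{smallmatrix}\right)$.

Take a nondeterministic Turing machine that runs in exponential time $T$, and an input word. The standard reduction to Post's correspondence problem [12, Chapter 8], with pairs of words for every possible move, gives morphisms $g,g':\Gamma^*\to\{1,2\}^*$ in polynomial time. A nonempty word $w$ with $g(w)=g'(w)$ exists if and only if the machine accepts. In that case there is one of length $O(T^2)$, since it spells out $O(T)$ configurations of length $O(T)$.

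Choose $m=O(\log T)$ so that $2^m$ exceeds this length, and apply Lemma 16 to $f(w)=\operatorname{val}(g(w))-\operatorname{val}(g'(w))$. The machine accepts if and only if $M(0)\in\overline S$. Hence Membership is NEXPTIME-hard.

Finally, apply Lemma 16 to $f=\operatorname{val}$. This gives $2m+2$ generators of size $4m+8$ with entries in $\{0,1,2,3\}$. The closure meets the line $M(y)$ in a finite set, which contains at least $2^{2^m-1}$ points with $y>0$. Any defining equations must include one whose restriction to the line is nonzero and has all these positive roots. Its degree is at least $2^{2^m-1}$. By Descartes' rule of signs, so is its number of monomials. □

### 8.3 Context-Free Languages

The same construction gives lower bounds for the context-free closure problem posed in [1].

**Proposition 17.** *For sets of matrices given by context-free grammars, Membership is 2-NEXPTIME-hard, and defining equations may need triply exponential degree and length.*

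*Proof.* Use the grammar
$$X_0\to{\triangleright}\,X\,{\triangleleft},\qquad X\to\gamma\quad(\gamma\in\Gamma),\qquad X\to a_i\,XX\,b_i\quad(1\le i\le m).$$
Let $A_j(a_i)$ be the matrix $A_j(\gamma,i)$ above, let $A_j(b_i)$ be its transpose, and let $A_j(\gamma)$ be the identity. Let $f$ ignore the letters $a_i,b_i$.

The counter now records the nesting depth. All the $c_j$ equal $1$ exactly when each $a_i$ is the correct increment for its depth, which forces the depth to stay below $2^m$. Finitely many words have this property, and their projections to $\Gamma^*$ are all the words of length between $1$ and $2^{2^m-1}$. The proof of Lemma 16 therefore applies with this length bound, and both arguments above gain one exponential. □
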